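# Sharp conditions for maximal functions along convex curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the convex plane curves whose maximal operator is bounded on $L^2$. For all other convex curves the operator is unbounded on every $L^p$, $p<\infty$. A local form of the condition determines the convex curves along which $L^2$ functions, or bounded functions, can be differentiated almost everywhere. When the tangent directions are lacunary, we obtain a characterization for all $1<p<\infty$.

## 1. Introduction

Let $\gamma$ be continuous and convex on $[0,\infty)$ with $\gamma(0)=0$, and let $\Gamma(t)=(t,\gamma(t))$. We study the operator
$$\mathcal Mf(x)=\sup_{r>0}\frac1r\int_0^r|f(x-\Gamma(t))|\,dt .$$
The problem of deciding for which curves $\mathcal M$ is bounded, and for which curves the averages converge almost everywhere, goes back to Stein and Wainger [16]. For convex curves that may be infinitely flat, the known results involve the function
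$$h(t)=t\gamma'(t)-\gamma(t).$$
Here $\gamma'$ is the right derivative, so $-h(t)$ is the intercept of a tangent line.

For $C^2$ curves with $\gamma'(0)=0$, Nagel, Vance, Wainger and Weinberg [10] proved that the Hilbert transform along the odd extension of $\gamma$ is bounded on $L^2$ if and only if $h$ is *doubling*, that is, $h(Ct)\ge2h(t)$ for some $C$. They also showed that doubling is sufficient for the $L^2$ boundedness of $\mathcal M$ [11]. Bounds for all $p>1$ hold if $\gamma'$ is doubling [5], or if $th'(t)\gtrsim h(t)$ [4].

None of these conditions is necessary for $\mathcal M$. To our knowledge, no necessary and sufficient condition was known for any $1<p<\infty$. We give one for $2\le p<\infty$. (For the different operator formed from the dyadic dilates of a fixed convex curve, an $L^2$ characterization is in [13].)

Our argument resembles in part the treatment of the curve $(t,|t|^m)$ by Seeger and Tao [12, §§4–5]. They remove from each dyadic average a part controlled by a standard maximal function, and they localize the rest to frequencies normal to the arc. The supremum is then replaced by a square function. This square function lies halfway between a trivial $\ell^1$ estimate and a maximal $\ell^\infty$ estimate.

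For a general convex curve, many arcs share the same normal frequencies, and the square function of the individual arcs may be unbounded. We therefore group the arcs into blocks, form the square function of the block maximal functions, and repeat the procedure inside each block. For $p=2$ orthogonality suffices to sum the blocks. For $p<2$ the interpolation between $\ell^1$ and $\ell^\infty$ closes the estimate. We also show that if the procedure does not terminate, there is a set of Kakeya type adapted to the curve.

Several ideas are borrowed. Angular decompositions and the bootstrap in $p$ originate in [9], [5], [7], and induction on the order of lacunarity appears in [14], [1]. The parallelograms of Lemma 2.2 follow [4]. Our covering condition is modeled on the cone condition of Nagel and Stein [8]. The use of trees and critical percolation follows the work of Bateman and Katz [3] and Bateman [2] on directional maximal operators.

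After stating the results we collect some preliminary estimates in §2. In §3 we select the centers that define the blocks. The $L^2$ estimate is proved in §4, and the necessity of our conditions in §5. Exponents below $2$ are treated in §6, and §7 contains examples.

### The characterization

For $k\in\mathbb Z$ and $s\in\mathbb R$ put
$$s_k=\gamma'(2^k),\qquad a_k=h(2^k),\qquad \lambda_k(s)=2^k|s_k-s|.$$

Given $1<\rho\le2$, the *annuli* about $c\in\mathbb R$ are the intervals $c\pm[\rho^j,\rho^{j+1})$, $j\in\mathbb Z$. A subset of $\mathbb R$ has *order* $0$ if it contains at most one point. It has order $\le n$ if, for some center $c$, its intersection with each annulus about $c$ has order $\le n-1$. It is *lacunary* if it has finite order for some $\rho$.

We consider two conditions.

**(C)** There is an $N$ such that, for all $s\in\mathbb R$ and $r>0$, the set $\{a_k:\lambda_k(s)\le r\}$ can be covered by $N$ intervals of length $r$.

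**(L)** The set $\{a_k:k\in\mathbb Z\}$ is lacunary.

**Theorem 1.1.** *The following statements are equivalent.*

1. *$\mathcal M$ is bounded on $L^p(\mathbb R^2)$ for all $2\le p\le\infty$.*
2. *$\mathcal M$ is bounded on $L^p(\mathbb R^2)$ for some $p<\infty$.*
3. *There is a $C$ such that $|\{\mathcal M\chi_E\ge1/2\}|\le C|E|$ for all Borel sets $E$.*
4. *Conditions* (C) *and* (L) *hold.*

**Corollary 1.2.** *The following statements are equivalent.*

1. *For every $f\in L^2_{\rm loc}(\mathbb R^2)$,*
$$\lim_{r\to0}\frac1r\int_0^rf(x-\Gamma(t))\,dt=f(x)\quad\text{for almost every }x.$$
2. *The same holds for every characteristic function of a Borel set.*
3. *Conditions* (C) *and* (L) *hold with $k$ restricted to $k\le0$.*

### Exponents below 2

**Theorem 1.3.** *Suppose that the set of slopes $\{s_k\}$ is lacunary, and let $1<p<\infty$. Then $\mathcal M$ is bounded on $L^p(\mathbb R^2)$ if and only if* (C) *holds.*

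*Remarks 1.4.*

(i) Doubling of $h$ implies (C) and (L), and doubling of $\gamma'$ implies (C) and the lacunarity of the slopes. So the theorems contain the maximal estimates of [11] and [5] for plane curves. See §7.

(ii) Neither of (C) and (L) implies the other.

(iii) Conditions (C) and (L) do not give boundedness for all $p>1$. The failure of such bounds under doubling of $h$ is a known phenomenon (cf. [4], [6]), and we include a short example for $p<3/2$. We do not characterize boundedness for $p<2$ without the hypothesis of Theorem 1.3.

## 2. Preliminaries

**Notation.** Let $I_k=[2^k,2^{k+1}]$ and
$$A_kf(x)=2^{-k}\int_{I_k}f(x-\Gamma(t))\,dt,\qquad M_Wf=\sup_{k\in W}|A_kf|\quad(W\subset\mathbb Z).$$
Then $\mathcal Mf$ and $M_{\mathbb Z}|f|$ agree up to a factor $2$. By monotone convergence it suffices to estimate $M_W$ uniformly over finite intervals $W$ of integers.

We fix an even smooth function $\varphi$ with $0\le\varphi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Adding a constant to $\gamma$ translates all the $A_kf$ by the same vector. Adding a linear function conjugates the $A_k$ by a shear. Both operations preserve (C), (L) and the norms of the $M_W$.

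### 2A. Tangent lines

For $0<t\le u$ and $s\in\mathbb R$, convexity and the definition of $h$ give
$$t\,(\gamma'(u)-\gamma'(t))\le h(u)-h(t)\le u\,(\gamma'(u)-\gamma'(t)),\tag{2.1}$$
$$\gamma(t)-st=-h(t)+t(\gamma'(t)-s).\tag{2.2}$$
In particular, $s_k$ and $a_k$ are nondecreasing.

If either sequence is constant on $W$, then all the arcs $\Gamma(I_k)$, $k\in W$, except possibly the last one lie on a single line. In that case the one-dimensional maximal theorem bounds $M_W$ on $L^p$, $p>1$. We call such a family of arcs *collinear*.

The multiplier $m_k$ of $A_k$ has a phase with monotone derivative. If this derivative does not change sign on $I_k$, van der Corput's lemma gives
$$|m_k(\xi)|\lesssim\Big(2^k\inf_{t\in I_k}|\xi_1+\gamma'(t)\xi_2|\Big)^{-1}.\tag{2.3}$$

**Lemma 2.1.** *Assume* (C). *For all $s\in\mathbb R$ and $R>0$, at most $7N+1$ indices satisfy $R<\lambda_k(s)\le2R$.*

*Proof.* If $s_k>s$, then $\lambda_{k'}\ge2\lambda_k$ for all $k'>k$. So at most one of the indices has $s_k>s$.

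For the other indices, set $y_k=s2^k-\gamma(2^k)=a_k+\lambda_k$. If $k'<k$ are two of them, then
$$y_k-y_{k'}=\int_{2^{k'}}^{2^k}(s-\gamma'(t))\,dt\ge\lambda_k/2>R/2 .$$
By (C), these $y_k$ lie in $N$ intervals of length $3R$. ∎

### 2B. Two auxiliary maximal operators

Let $\Phi_b$ be the operator with multiplier $\varphi(b\xi_2)$. Put $b_k=\max(|a_k|,|a_{k+1}|)$ and
$$K^+=\{k:a_k\ge0,\ b_k>0\},\qquad K^-=\{k:a_{k+1}\le0,\ b_k>0\}.$$

**Lemma 2.2.** *Let $W\subset K^+\cup K^-$ be finite, and let $b_k/2\le\beta_k\le b_k$. Then*
$$\Big\|\sup_{k\in W}|A_k\Phi_{\beta_k}f|\Big\|_2\le C\|f\|_2$$
*with an absolute constant $C$.*

*Proof.* By (2.1) and (2.2), $|\gamma(t)-s_kt|\le3b_k$ on $I_k$. Hence the kernel of $A_k\Phi_{\beta_k}$ is dominated by $C\sum_{j\ge0}2^{-j}|R_{k,j}|^{-1}\chi_{R_{k,j}}$, where
$$R_{k,j}=\{x:|x_1|\le2^{k+1},\ |x_2-s_kx_1|\le2^jb_k\}.$$
Fix $j$.

For $k<k'$ in $K^+$ we have $b_k\le b_{k'}$, and (2.1) gives $2^k(s_{k'}-s_k)\le b_{k'}$. Thus $R_{k,j}\subset3R_{k',j}$. The Vitali argument, selecting large indices first, shows that the maximal operator over these parallelograms is of weak type $(1,1)$ with an absolute constant. It is therefore bounded on $L^2$.

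If $k'$ is the largest element of $W\cap K^-$, then $2^k(s_{k'}-s_k)\le b_k$ for every $k\in W\cap K^-$. So $R_{k,j}$ lies in a parallelogram of comparable area with sides parallel to $(1,s_{k'})$ and $(0,1)$. The strong maximal theorem, in sheared coordinates, completes the proof. ∎

The next lemma is a case of the argument in [8].

**Lemma 2.3.** *Assume* (C). *The operator*
$$\mathcal Ng(y)=\sup_k\ \sup_{\substack{r>0\\2r\ge2^k|s_k|}}\frac1{2r}\int_{-r}^r|g(y-\gamma(2^k)-v)|\,dv$$
*is bounded on $L^p(\mathbb R)$ for $p>1$, with a norm controlled by $p$ and $N$.*

*Proof.* Let $Y(r)=\{\gamma(2^k):2^k|s_k|\le2r\}$. By (2.2) and (C) with $s=0$, this set is covered by $N$ intervals of length $6r$.

If $\mathcal Ng(y)>\alpha$, then $y\in J+Y(r)$ for an interval $J$ of radius $r$ on which $|g|$ has mean greater than $\alpha$. Choose disjoint such intervals $J_i$, of radii $r_i$, so that every $J$ lies in some $5J_i$ with $r\le2r_i$. Then
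$$|\{\mathcal Ng>\alpha\}|\le\sum_i|5J_i+Y(2r_i)|\lesssim N\sum_ir_i\lesssim N\alpha^{-1}\|g\|_1 .$$
Now interpolate with the $L^\infty$ bound. ∎

### 2C. Vector-valued inequalities

**Lemma 2.4.** *Let $1<p\le2$, let $W$ be finite, and let $B=\|M_W\|_{L^p\to L^p}$.*

(a) *With $q=2p/(p+1)$,*
$$\Big\|\Big(\sum_{k\in W}|A_kg_k|^2\Big)^{1/2}\Big\|_q\le B^{1/2}\Big\|\Big(\sum_{k\in W}|g_k|^2\Big)^{1/2}\Big\|_q .$$

(b) *If $G$ runs over disjoint subsets of $W$ with $\|M_G\|_{L^p\to L^p}\le B_0$, then*
$$\Big\|\Big(\sum_G|M_Gg_G|^2\Big)^{1/2}\Big\|_p\le B_0^{p/2}B^{1-p/2}\Big\|\Big(\sum_G|g_G|^2\Big)^{1/2}\Big\|_p .$$

*Proof.* The map $\{g_k\}\mapsto\{A_kg_k\}$ has norm at most $1$ on $L^1(\ell^1)$. By positivity it has norm at most $B$ on $L^p(\ell^\infty)$. Complex interpolation at the midpoint gives (a).

For (b), consider the linear map $\{g_G\}\mapsto\{(A_kg_G)_{k\in G}\}$. It has norm at most $B_0$ from $L^p(\ell^p)$ to $L^p(\ell^p(\ell^\infty))$, and at most $B$ from $L^p(\ell^\infty)$ to $L^p(\ell^\infty(\ell^\infty))$. Interpolate again. ∎

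## 3. Selection of centers

By induction on the order, passing to a subset does not increase the order of a set, and adding a point increases it by at most one.

Fix $0<\varepsilon\le1$ and an integer $m\ge0$. We define the *height* of an interval $W$ of integers, finite or not, as follows.

- $W$ has height $\ge0$ if it contains at least $m+2$ elements.
- $W$ has height $\ge n+1$ if it contains finite intervals $W_1<W_2$, both of height $\ge n$, such that
$$d:=a_{\min W_2}-a_{\max W_1}>0,\qquad a_{\max W_i}-a_{\min W_i}\le\varepsilon d\quad(i=1,2).\tag{3.1}$$

An interval of height $\ge n$ always contains a finite interval of height $\ge n$.

**Lemma 3.1.** *If $W$ does not have height $\ge n$, then $\{a_k:k\in W\}$ has order $\le m+n$ with respect to $\rho=1+\varepsilon/2$.*

*Proof.* For $n=0$ the set has at most $m+1$ points. Assume the assertion for $n$, and suppose that $W$ does not have height $\ge n+1$.

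Call a bounded interval $J\subset\mathbb R$ *heavy* if $\{k\in W:a_k\in J\}$ has height $\ge n$. Any two heavy intervals satisfy
$$\operatorname{dist}(J,J')\le\varepsilon^{-1}\max(|J|,|J'|),$$
since otherwise they would produce a pair as in (3.1).

Thus the compact intervals $\{y:\operatorname{dist}(y,J)\le|J|/\varepsilon\}$, with $J$ heavy, intersect pairwise. They therefore have a common point $c$. (If no interval is heavy, take any $c$.)

An annulus $J$ about $c$ has $\operatorname{dist}(c,J)=2|J|/\varepsilon$, so it is not heavy. The induction hypothesis applies to each annulus. ∎

## 4. The $L^2$ estimate

**Proposition 4.1.** *Assume* (C). *Let $W$ be a finite interval of integers such that $\{a_k:k\in W\}$ has order $\le n$ with respect to $\rho$. Then*
$$\|M_W\|_{L^2\to L^2}\le(C_\rho N)^{(n+1)/2}.$$

*Proof.* Let $B_n$ be the supremum of these norms, for fixed $N$ and $\rho$. The collinear case gives $B_0\lesssim1$. It suffices to prove
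$$B_n\lesssim_\rho N^{1/2}(B_{n-1}+1).\tag{4.1}$$

Adding a constant to $\gamma$, we may take the center to be $0$. We discard the last index of $W$, the index with $a_k<0<a_{k+1}$ if there is one, and the collinear family with $a_k=a_{k+1}=0$. These contribute $O(1)$ to the norm.

The remaining indices form a set $W'\subset K^+\cup K^-$. We divide it into the blocks
$$G=\{k\in W'\cap K^\pm:\rho^j\le b_k<\rho^{j+1}\},\qquad\text{and put }b_G=\rho^j .$$
Each block is an interval, because $b_k$ is monotone on each of $K^\pm$.

For a block in $K^-$, the numbers $a_k$ lie in one annulus. For a block in $K^+$, the same is true once its first index is removed. Hence
$$\|M_G\|_{L^2\to L^2}\le B_{n-1}+1.\tag{4.2}$$

For $\xi_2\ne0$, write $s=-\xi_1/\xi_2$, $r=1/|\xi_2|$ and $\lambda_k=\lambda_k(s)$. We say that $k$ is *resonant* at $\xi$ if
$$\min(\lambda_k,\lambda_{k+1})\le r\qquad\text{or}\qquad s_k<s<s_{k+1}.$$
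If $k$ is not resonant, (2.3) gives $|m_k(\xi)|\lesssim r/\min(\lambda_k,\lambda_{k+1})$. Lemma 2.1, applied with $R=2^ir$ for $i\ge0$, then yields
$$\sum_{k\text{ not resonant at }\xi}|m_k(\xi)|^2\lesssim N.\tag{4.3}$$

Let $\Omega_G$ be the set of $\xi$ for which $r\le b_G$ and some $k\in G$ is resonant. We claim that
$$\sum_G\chi_{\Omega_G}(\xi)\lesssim_\rho N.\tag{4.4}$$

Fix $\xi$. At most one index satisfies $s_k<s<s_{k+1}$. By (C), there are $N$ intervals $V$ of length $r$ such that every other resonant index has $a_k$ or $a_{k+1}$ in some $V$.

Fix $V$. By monotonicity, all but two of the indices associated with $V$ have both $a_k$ and $a_{k+1}$ in $V$. For these indices $v\le b_k\le v+r$, where $v=\operatorname{dist}(0,V)$. If such an index belongs to a block with $b_G\ge r$, then
$$\max(v/\rho,r)\le b_G\le v+r .$$
The two bounds have ratio at most $\rho+1$, which leaves $O_\rho(1)$ blocks. This proves (4.4).

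Define $f_G$ by
$$\widehat{f_G}(\xi)=(1-\varphi(b_G\xi_2))\chi_{\Omega_G}(\xi)\widehat f(\xi).$$
For $k\in G$, write
$$A_kf=A_k\Phi_{b_G}f+A_kf_G+e_k .$$
The factor $1-\varphi(b_G\xi_2)$ vanishes unless $r\le b_G$. So $\widehat{e_k}$ vanishes wherever $k$ is resonant, and $|\widehat{e_k}|\le|m_k\widehat f|$. We obtain
$$M_{W'}f\le\sup_G\sup_{k\in G}|A_k\Phi_{b_G}f|+\Big(\sum_G|M_Gf_G|^2\Big)^{1/2}+\Big(\sum_k|e_k|^2\Big)^{1/2}.$$

The first term is bounded by Lemma 2.2. By (4.2), (4.4) and Plancherel's theorem, the second has $L^2$ norm $\lesssim_\rho N^{1/2}(B_{n-1}+1)\|f\|_2$. By (4.3), the third has norm $\lesssim N^{1/2}\|f\|_2$. This proves (4.1). ∎

## 5. Necessity of the conditions

**Proposition 5.1.** *Let $Z$ be $\mathbb Z$ or a half-line in $\mathbb Z$, and suppose that* (C) *or* (L) *fails for $k\in Z$. For every $0<\eta<1$ there are a finite set $\mathcal K\subset Z$ and a random Borel set $P\subset\mathbb R^2$ such that, for all $z,x\in\mathbb R^2$,*
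$$\mathbb P(z\in P)\le\eta,\qquad\mathbb P\big(x-\Gamma(I_k)\subset P\text{ for some }k\in\mathcal K\big)\ge1-\eta.\tag{5.1}$$

*Proof.* **Failure of (C).** The numbers $a_k$ with $s_k\ge s$ and $\lambda_k(s)\le r$ always lie in one interval of length $r$, by the second inequality in (2.1). So for every $L$ there are $s$, $r$ and indices $k_1<\dots<k_{L+1}$ in $Z$ such that
$$s_{k_i}<s,\qquad\lambda_{k_i}(s)\le r,\qquad a_{k_{i+1}}-a_{k_i}>r .$$

For $i\le L$ we have $s_{k_i}\le\gamma'<s$ on $I_{k_i}$. Applying (2.2) at $2^{k_i}$ and integrating $\gamma'-s$, we get
$$|\gamma(t)-st+a_{k_i}|\le2r,\qquad t\in I_{k_i}.\tag{5.2}$$

Select each interval $[jr,(j+1)r)$, $j\in\mathbb Z$, independently with probability $\eta/6$. Let $P$ be the set of $z$ for which $z_2-sz_1$ is within $2r$ of a selected interval. Then $\mathbb P(z\in P)\le\eta$.

For any $x$, the $L$ numbers $x_2-sx_1+a_{k_i}$ lie in distinct intervals. If the $i$th of these intervals is selected, (5.2) gives $x-\Gamma(I_{k_i})\subset P$. The probability that none is selected is $(1-\eta/6)^L$, which is at most $\eta$ for large $L$.

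**Failure of (L).** Choose an integer $D\ge6/\eta$. Put $\varepsilon=1/(8D)$ and choose $m$ with $2^{-m}\le\varepsilon$. By Lemma 3.1, $Z$ has height $\ge D$. This is the only consequence of the failure of (L) that we use.

There is thus a binary tree of depth $D$ whose vertices are finite intervals of integers. The two children of each inner vertex satisfy (3.1), and each leaf has at least $m+2$ elements. Let $\mathcal K$ consist of the smallest element of each leaf.

Consider an inner vertex $\nu$ with children $W_1<W_2$, and let $d$ be as in (3.1). Put
$$u_i=2^{\max W_i},\qquad s=\gamma'(u_2),\qquad c_1=h(u_1),\qquad c_2=c_1+d .$$
We claim that
$$|\gamma(t)-st+c_i|\le4\varepsilon d\qquad\text{for }t\in I_k,\ k\in\mathcal K\cap W_i.\tag{5.3}$$

For such $t$ we have $2^{\min W_i}\le t\le\varepsilon u_i$. Hence $|h(t)-c_i|\le\varepsilon d$. If $i=2$, then (2.1) gives $0\le t(s-\gamma'(t))\le\varepsilon d$. If $i=1$, it gives
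$$0\le t(s-\gamma'(t))=t(\gamma'(u_1)-\gamma'(t))+\frac t{u_1}\,u_1(s-\gamma'(u_1))\le\varepsilon d+\varepsilon(1+\varepsilon)d .$$
In both cases (5.3) follows from (2.2).

Let the $\omega_\nu$ be independent and uniformly distributed on $[0,1)$. With the $s$ and $d$ belonging to $\nu$, set
$$U_\nu=\Big\{z:\frac{z_2-sz_1}{2d}+\omega_\nu\in\big[-2\varepsilon,\tfrac12+2\varepsilon\big]+\mathbb Z\Big\}.$$

For any $x$, the two numbers $(x_2-sx_1+c_i)/(2d)+\omega_\nu$, $i=1,2$, differ by $1/2$. One of them therefore lies in $[0,1/2]+\mathbb Z$. For that $i$, (5.3) gives
$$x-\Gamma(I_k)\subset U_\nu\qquad\text{for all }k\in\mathcal K\cap W_i.\tag{5.4}$$

Define
$$P=\bigcup_{\text{leaves }\ell}\ \bigcap_{\nu\text{ a proper ancestor of }\ell}U_\nu .$$
Given $x$, descend from the root, always choosing a child for which (5.4) holds. This produces $k\in\mathcal K$ with $x-\Gamma(I_k)\subset P$. So the second probability in (5.1) equals $1$.

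For fixed $z$, the events $z\in U_\nu$ are independent and have probability $\frac12(1+1/D)$. Hence $\mathbb P(z\in P)=q_D$, where
$$q_0=1,\qquad q_{n+1}=(1+1/D)\,q_n(1-q_n/2).$$
It follows that $q_{n+1}^{-1}\ge(1+1/D)^{-1}(q_n^{-1}+\frac12)$. Iterating, we get $q_D\le2e/D\le\eta$. ∎

**Proof of Theorem 1.1.** Proposition 4.1 and the trivial $L^\infty$ bound show that (4) implies (1). Clearly (1) implies (2), and (2) implies (3).

Suppose that (3) holds and (4) fails. Take $P$ and $\mathcal K$ from Proposition 5.1. Let $\Delta$ be a disc centered at the origin that contains the arcs $\Gamma(I_k)$, $k\in\mathcal K$.

If $x\in\Delta$ and $x-\Gamma(I_k)\subset P$, then $\mathcal M\chi_{P\cap2\Delta}(x)\ge1/2$. Taking expectations in (3) gives
$$(1-\eta)|\Delta|\le4C\eta|\Delta| .$$
This is false for small $\eta$. ∎

**Proof of Corollary 1.2.** Assume (3), and replace $\gamma$ on $[1,\infty)$ by its tangent line at $1$. The new curve satisfies (C) and (L), so its maximal operator is bounded on $L^2$. Since the averages converge for continuous functions, (1) follows. Clearly (1) implies (2).

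If (3) fails, then (C) or (L) fails on $\{k\le-n\}$ for every $n\ge1$, because finitely many indices affect neither condition. Let $P_n$ be the corresponding random set with $\eta=2^{-n-1}$, and let $P=\bigcup_nP_n$. By the Borel–Cantelli lemma and Fubini's theorem, almost surely
$$\limsup_{r\to0}\frac1r\int_0^r\chi_P(x-\Gamma(t))\,dt\ge\frac12\quad\text{for almost every }x.$$
On the other hand, $\mathbb P(z\in P)\le1/2$ for every $z$. So with positive probability the complement of $P$ has positive measure, and (2) fails. ∎

## 6. Lacunary slopes

We prove Theorem 1.3. The necessity of (C) follows from Theorem 1.1. For sufficiency we may assume $1<p<2$.

Let $W$ be a finite interval such that $\{s_k:k\in W\}$ has order $\le n$, and put $B=\|M_W\|_{L^p\to L^p}<\infty$. We show by induction on $n$ that $B\lesssim1$. In this section constants depend only on $n$, $p$, $N$ and $\rho$. The case $n=0$ is collinear.

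**The blocks.** After a shear, the center is $0$. We discard the last index of $W$ and the indices with $s_k\le0\le s_{k+1}$. These form a collinear family together with at most three further indices. We treat the positive and the negative slopes separately, so from now on all slopes have the same sign.

For each annulus, the indices for which both $s_k$ and $s_{k+1}$ lie in it form one block. Every remaining index is a block by itself. By the induction hypothesis, $\|M_G\|_{L^p\to L^p}\lesssim1$ for every block $G$.

Let $\sigma_G$ and $\sigma_G'$ be the smallest and largest of the numbers $|s_k|$, $|s_{k+1}|$, $k\in G$. Each interval $[\rho^j,\rho^{j+1})$ meets $[\sigma_G,\sigma_G']$ for at most three blocks. So the functions
$$\psi_G(u)=\varphi\Big(\frac u{2\sigma_G'}\Big)\Big(1-\varphi\Big(\frac{4u}{\sigma_G}\Big)\Big)$$
have supports of bounded overlap. Note that $\psi_G(u)=1$ for $\sigma_G/2\le|u|\le2\sigma_G'$. Let $Q_G$ be the operator with multiplier $\psi_G(\xi_1/\xi_2)$.

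For $k\in G$, put
$$\mu_k=2^k\min(|s_k|,|s_{k+1}|),\qquad\varphi_k(\xi)=\varphi(2^k\xi_1)\varphi(\mu_k\xi_2).$$
Let $S_k$ have multiplier $\varphi_k$. For $l\ge1$, let $L_{k,l}$ have multiplier
$$\big(1-\psi_G(\xi_1/\xi_2)\big)\big(\varphi_k(2^{-l}\xi)-\varphi_k(2^{1-l}\xi)\big).$$
Then
$$A_k=A_kS_k+A_k(\mathrm{Id}-S_k)Q_G+\sum_{l\ge1}A_kL_{k,l}.\tag{6.1}$$

On the support of the multiplier of $L_{k,l}$ we have $\max(2^k|\xi_1|,\mu_k|\xi_2|)\approx2^l$. Also, $\mu_k$ equals $\lambda_k(0)$ or $\lambda_{k+1}(0)/2$. By Lemma 2.1, these supports have bounded overlap in $k$, uniformly in $l$.

All the multipliers just defined satisfy $|\partial^\alpha m(\xi)|\le C_\alpha|\xi_1|^{-\alpha_1}|\xi_2|^{-\alpha_2}$ uniformly. The Marcinkiewicz multiplier theorem [15] and Khinchine's inequality therefore give, for $1<q<\infty$,
$$\Big\|\Big(\sum_G|Q_Gf|^2\Big)^{1/2}\Big\|_q+\sup_l\Big\|\Big(\sum_k|L_{k,l}f|^2\Big)^{1/2}\Big\|_q\lesssim_q\|f\|_q.\tag{6.2}$$

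**The first term in (6.1).** Let $M_1$ be the Hardy–Littlewood operator in the first variable. Since $t\le2^{k+1}$ on $I_k$,
$$|A_kS_kf(x)|\lesssim2^{-k}\int_{I_k}\int\mu_k^{-1}(1+|v|/\mu_k)^{-2}\,M_1f(x_1,x_2-\gamma(t)-v)\,dv\,dt.\tag{6.3}$$

Let $k'\in\{k,k+1\}$ be an index with the smaller value of $|s_{k'}|$. The image of $2^{-k}\chi_{I_k}dt$ under $\gamma$ has a density that decreases away from the endpoint $\gamma(2^{k'})$. It is therefore dominated by a superposition, of total mass $2$, of averages over intervals centered at $\gamma(2^{k'})$.

The kernel in $v$ is dominated by a superposition, of bounded mass, of averages over centered intervals of radius at least $\mu_k$. The convolution of averages of radii $r$ and $r'$ is at most twice the average of radius $r+r'$.

Since $2\mu_k\ge2^{k'}|s_{k'}|$, the right side of (6.3) is at most $C\mathcal N(M_1f)(x)$, with $\mathcal N$ acting in the second variable. By Lemma 2.3,
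$$\Big\|\sup_k|A_kS_kf|\Big\|_p\lesssim\|f\|_p .$$

**The second term.** Let $M_*$ be the strong maximal operator. Then $|(\mathrm{Id}-S_k)g|\lesssim M_*g$. We apply Lemma 2.4(b), the Fefferman–Stein inequality in each variable, and (6.2). This gives
$$\Big\|\sup_G\sup_{k\in G}|A_k(\mathrm{Id}-S_k)Q_Gf|\Big\|_p\lesssim\Big\|\Big(\sum_G|M_GM_*Q_Gf|^2\Big)^{1/2}\Big\|_p\lesssim B^{1-p/2}\|f\|_p .$$

**The third term.** Where $\psi_G(\xi_1/\xi_2)\ne1$, we have $|\xi_1|\ge2\sigma_G'|\xi_2|$ or $|\xi_1|\le\sigma_G|\xi_2|/2$. In either case $\xi_1+\gamma'(t)\xi_2$ has constant sign on $I_k$, and
$$2^k|\xi_1+\gamma'(t)\xi_2|\ge\tfrac12\max(2^k|\xi_1|,\mu_k|\xi_2|).$$
By (2.3) and the bounded overlap, the map $f\mapsto\{A_kL_{k,l}f\}_k$ has norm $O(2^{-l})$ from $L^2$ to $L^2(\ell^2)$.

By Lemma 2.4(a) and (6.2), the same map has norm $O(B^{1/2})$ from $L^q$ to $L^q(\ell^2)$, where $q=2p/(p+1)$. Since $q<p<2$, interpolation gives some $\theta>0$ with
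$$\Big\|\Big(\sum_k|A_kL_{k,l}f|^2\Big)^{1/2}\Big\|_p\lesssim2^{-\theta l}(1+B^{1/2})\|f\|_p .$$

Summing in $l$ and collecting the three terms, we obtain
$$B\lesssim1+B^{1-p/2}+B^{1/2}.$$
Since $B$ is finite, it follows that $B\lesssim1$. ∎

## 7. Examples

As noted in §5, the indices with $s_k\ge s$ contribute only one interval in (C). We use this without further comment.

**7A. Doubling.** Suppose that $h(2^ct)\ge2h(t)$ for a positive integer $c$. If $s_{k+c}\le s$, then (2.1) gives
$$\lambda_k(s)\ge2^{-c}(a_{k+c}-a_k)\ge2^{-c}a_k .$$
Since $h\ge0$, this proves (C). Each dyadic annulus about $0$ contains at most $c$ of the $a_k$, which proves (L).

If $\gamma'\ge0$ is doubling, then the slopes are lacunary for the same reason. Moreover $h$ is doubling, because $h(Ct)-h(t)\ge t\gamma'(t)\ge h(t)$.

**7B. Boundedness without doubling.** Let $\gamma=0$ on $[0,2]$, and let $\gamma'=2^j$ on $[2^{j^2},2^{(j+1)^2})$ for $j\ge1$. The slopes are lacunary.

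If $s_k<s_{k'}\le s$, then $\lambda_k(s)\ge2^ks_k\ge a_k$. The indices with the largest slope not exceeding $s$ all give the same $a_k$. So (C) holds, and $\mathcal M$ is bounded for all $p>1$. However, $h$ is constant over arbitrarily many dyadic scales.

In the remaining examples $\gamma$ vanishes near $0$ and is piecewise linear. A jump of $h$ by $d$ at $t$ corresponds to a jump of $\gamma'$ by $d/t$.

**7C. (L) without (C).** Let $h$ jump by $2^j$ at $t=2^{j^2}$, $j\ge1$. Its values $2^{j+1}-2$ form a lacunary set. With $s=\lim_{t\to\infty}\gamma'(t)$ we have $\lambda_{j^2}(s)\le2^{1-j}\le1$ for all $j\geq 1$. So (C) fails.

**7D. (C) without (L).** Let $v(k)$ be the $2$-adic valuation of $k$, and put $w_v=2^{4^{v+1}}$. Let $h$ jump by $w_{v(k)}$ at $t=2^k$, $k\ge1$.

Given $s$ and $r$, let $k_1\le k_2$ be the smallest and largest positive indices with $s_k\le s$ and $\lambda_k(s)\le r$, if there are any. If $k_1<k_2$, a unique $j\in(k_1,k_2]$ has the largest valuation $v$. We have $j-k_1\le2^v$ and $k_2-j<2^v$, and hence
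$$r\ge\lambda_{k_1}(s)\ge2^{-2^v}w_v .$$
The other jumps in $(k_1,k_2]$, which occur only if $v\ge1$, add up to at most $2^{v+1}w_{v-1}\le r$. Thus (C) holds with $N=4$.

For large $v$, the two halves of each interval $[i2^{v+1},(i+1)2^{v+1})$, $i\ge0$, satisfy (3.1) with $d=w_v$. So the heights are unbounded for all $\varepsilon$ and $m$. The argument of §5 shows that $\mathcal M$ is unbounded, and (L) fails by Theorem 1.1.

**7E. Small exponents.** Let $\gamma'=k$ on $[2^k,2^{k+1})$ for $k\ge1$, and let $\gamma=0$ on $[0,2]$. Then $a_k=2^{k+1}-2$ for $k\ge0$, so $h$ is doubling.

For a large integer $K$, put $\delta=1/(4K)$. Let $f$ be the characteristic function of
$$\mathbb Z^2+[-\delta/K,\delta/K]\times[-2\delta,2\delta],$$
a set of density $K^{-3}/2$.

On $I_k$ we have $\gamma(t)=kt-a_k$, with $a_k$ an integer. Hence, for $1\le k\le K$,
$$A_kf\ge2\delta/K\quad\text{on }E_k=\{x:\operatorname{dist}(x_2-kx_1,\mathbb Z)\le\delta\}.$$
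The sets $E_k$ have density $2\delta$ and are pairwise independent on the torus. Their union therefore has density at least $3/8$.

Truncating $f$ to large squares, we see that $L^p$ boundedness of $\mathcal M$ requires $K^{-2p}\lesssim K^{-3}$. So $\mathcal M$ is unbounded for $p<3/2$.
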